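\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\cal P}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\begin{document}
\begin{center}
{\large ON RESIDUALIZING HOMOMORPHISMS AND\\ MONSTERS OF INTERMEDIATE GROWTH}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Residualizing homomorphisms of hyperbolic groups, studied by A. Ol'\-shanskii and A. Minasyan, produce finitely
generated groups with very few subgroups. We prove a theorem of the same type for finite extensions of right-angled
Coxeter groups, in which the growth rate is controlled as well. It yields an infinite finitely generated simple group of
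intermediate growth all of whose proper subgroups are locally finite. This group is divisible and uniformly simple.
It also yields a residually finite group of intermediate growth in which every finitely generated subgroup is finite or
of finite index. The latter group is hereditarily just infinite, which answers a question of R. Grigorchuk.
\end{abstract}

\section{Introduction}
For a finite subset $S$ of a group, let $\gamma_S(r)$ be the number of elements that are products of at most $r$
factors from $S\cup S^{-1}$. The {\it growth rate} of $S$ is
$$\omega(S)=\lim_{r\to\infty}\gamma_S(r)^{1/r}=\inf_{r\ge 1}\gamma_S(r)^{1/r}~.$$
The group $\langle S\rangle$ has {\it intermediate growth} if $\omega(S)=1$ and $\gamma_S$ is not bounded by a
polynomial. Such groups are amenable. The first examples are due to R. Grigorchuk \cite{Grig}.

A. Ol'shanskii \cite{Olsh93} showed that a non-elementary hyperbolic group can be mapped onto another one injectively on a
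given finite set and surjectively on suitable given subgroups. A. Minasyan \cite{Min} replaced the finite set by a
quasiconvex one. Iterating these theorems one obtains ``monsters'', for example simple groups whose proper subgroups are all
conjugate into one prescribed subgroup \cite[Cor. 3]{Min}. Groups with very few subgroups were also the first
counterexamples to von Neumann's problem on amenability \cite{Olsh80}, and it is natural to ask whether
such a group can be amenable, or even of subexponential growth. The theorems just mentioned cannot be expected to decide
this, because they apply equally to hyperbolic groups with property (T), which have no infinite amenable quotients.

Our main results are the following two theorems.

\begin{thm}\label{simple} There exists an infinite finitely generated simple group $M$ of intermediate growth such that

$\bf 1)$ every proper subgroup of $M$ is locally finite;

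$\bf 2)$ every finite group embeds into $M$, and any two of its embeddings are conjugate in $M$.
\end{thm}

Thus a finite subset of $M$ generates either a finite group or the whole of $M$. Property 2) is the one that characterizes
P. Hall's universal group \cite{Hall-univ} among countable locally finite groups. It has the following consequence.

\begin{cor}\label{divisible} In the group $M$, elements of equal order are conjugate, and every element is a product of two
conjugates of any given non-trivial element. For every non-trivial element $w$ of a free group and every $g\in M$, the
equation $w(x_1,\dots,x_n)=g$ has a solution in $M$. In particular, $M$ is divisible.
\end{cor}

The first simple groups of intermediate growth were found by V. Nekrashevych \cite{Nek}, by dynamical methods. Infinite
finitely generated groups that are divisible, verbally complete or uniformly simple have been constructed by
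small cancellation methods (see \cite{Guba}, \cite{MO}, \cite{Mur}). We know of no earlier amenable example with any of these three
properties, or with property 1).

\vspace{.15cm}
\underline{\bf Definition.} An infinite residually finite group is {\it hereditarily just infinite} if, in each of
its subgroups of finite index, all non-trivial normal subgroups have finite index.

\begin{thm}\label{hji} There exists a finitely generated residually finite periodic group $R$ of intermediate growth such that

$\bf 1)$ every finitely generated subgroup of $R$ is finite or has finite index;

$\bf 2)$ $R$ is hereditarily just infinite.
\end{thm}

Every infinite finitely generated group has a just infinite quotient, and the study of just infinite groups reduces to
three classes: branch, simple and hereditarily just infinite groups. This is the basis of Grigorchuk's reduction of his Gap
Conjecture \cite{Grig-gap}. The first class contains groups of intermediate growth by \cite{Grig}. In \cite{Grig-Milnor}
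Grigorchuk asked whether the other two do. The simple case was settled in \cite{Nek}, and Theorem \ref{hji} settles
the remaining one. Infinite finitely generated residually finite periodic groups with property 1) were first constructed by
M. Ershov and A. Jaikin-Zapirain \cite{EJ}, using Golod--Shafarevich theory. That method gives no subexponential bound on growth.

Both theorems are obtained by iterating a statement modelled on \cite[Thm. 2]{Olsh93} and \cite[Thm. 1]{Min}, with
hyperbolic groups replaced by another class. For a simple graph $\Delta$ with vertex set $V$ let
$$W(\Delta)=\langle V~\|~v^2=1~(v\in V),~~uv=vu~(u,v \mbox{ not adjacent in }\Delta)\rangle~.$$
Note that the edges of $\Delta$ join the generators that do {\it not} commute.

\vspace{.15cm}
\underline{\bf Definition.} The class $\PP$ consists of the semidirect products $P=W\rtimes A$, where $W=W(\Delta)$, the
graph $\Delta$ is finite, non-empty and connected, each of its vertices lies in a complete subgraph on four vertices, and
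$A\le {\rm Aut}(\Delta)$. The decomposition is part of the data, and $A$ is called the {\it finite part} of $P$.
A homomorphism $\phi$ from $P$ to $P'=W'\rtimes A'\in\PP$ is {\it admissible} if $|P':\phi(P)|<\infty$ and there is a
homomorphism $A'\to A$ for which the composition $P\to P'\to A'\to A$ is the natural projection.

\vspace{.15cm}
For instance, the free product of four groups of order $2$ belongs to $\PP$.

\begin{thm}\label{main} Suppose $P\in\PP$, $S$ and $Z$ are finite subsets of $P$, $H\le P$ is finitely generated, $G\le P$ has
finite index, and $\varepsilon>0$. Then there are $P'=W'\rtimes A'\in\PP$ and an admissible homomorphism $\phi:P\to P'$ such that

$\bf 1)$ the composition $P\to P'\to A'$ is injective on $Z$;

$\bf 2)$ for every non-trivial $g\in Z\cap G$, the normal closure of $\phi(g)$ in $\phi(G)$ has finite index in $P'$;

$\bf 3)$ the subgroup $\phi(H)$ is finite or has finite index in $P'$;

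$\bf 4)$ $\omega\bigl(\phi(S)\bigr)<1+\varepsilon$.
\end{thm}

Several ingredients of the proof come from earlier work. The use of long prime cycles to obtain alternating quotients follows
H. Wilton \cite{Wilton} and M. Buran \cite{Buran}. The growth estimate rests on the inverted orbits of L. Bartholdi and
A. Erschler \cite{BE}, who also used them to control finitary permutations. It is close in spirit to the work of
R. Sauer and E. Schesler \cite{SS} on growth rates of ${\rm Aut}(F_n)$ and ${\rm EL}_n$. Treating a subgroup according to
the index of its closure is an idea of \cite{EJ}. Amenable limits of groups that are non-amenable at every stage
appear in \cite{OOS}.

The words ``locally finite'' in Theorem \ref{simple} cannot be replaced by ``finite'' for our group, since by 2) every finite
subgroup of $M$ lies in a larger one. So we do not decide whether an amenable Tarski monster exists. Nor do we
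obtain explicit bounds for the growth functions of $M$ and $R$.

\section{Preliminary Information}
Groups act on the left. Let $P=W\rtimes A\in\PP$, where $W=W(\Delta)$. For $T\subseteq V$ put $W_T=\langle T\rangle$. For $v\in V$ let
$C_v$ be generated by all vertices not adjacent to $v$, including $v$ itself. This is a subgroup $W_T$ with $T\ne V$.
The group $P$ is finitely presented. It contains a non-abelian free subgroup, because $\Delta$ contains a triangle.

\begin{lemma}\label{cox} $(a)$ For every finite set $Z\subset P\setminus\{1\}$ there is a finite quotient of $P$ in which
each $g\in Z$ lies outside the image of some $C_v$.

$(b)$ Every finite subgroup of $P$ is conjugate into $W_T\rtimes A_T$, where $T\subset V$ is a set of pairwise commuting
generators and $A_T$ is its stabilizer in $A$. In particular, $P$ has finitely many conjugacy classes of finite subgroups.
\end{lemma}

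\underline{Proof.} We use standard facts from \cite{Davis}. Since $W_T\cap W_{T'}=W_{T\cap T'}$ and $\Delta$ has no isolated
vertices, $\bigcap_v C_v=\{1\}$. Each $C_v$ is a retract of the residually finite group $W$, so it is closed in the
profinite topology of $W$, and hence of $P$. This gives $(a)$. The group $P$ acts on the Davis complex of $W$, a CAT(0) cube
complex whose cubes are the cosets of the finite subgroups $W_T$. A finite subgroup fixes a point and therefore stabilizes
a cube. This gives $(b)$. $\square$

\begin{lemma}\label{perm} $(a)$ Suppose a transitive group of degree $n$ is generated by cycles of odd prime lengths, one of
which has length at most $n-3$. Then it is the alternating group.

$(b)$ {\normalfont (\cite{Hall-Euler})} Suppose a subgroup of a finite direct product of non-abelian finite simple groups
projects onto each factor, and the kernels of these projections are pairwise distinct. Then it is the whole product.
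\end{lemma}

\underline{Proof of $(a)$.} A cycle of prime length cannot move a block having more than one point. So the group is primitive,
and Jordan's theorem \cite[Thm. 13.9]{Wie} applies. $\square$

\begin{lemma}\label{metab} Let $\Lambda$ be a finitely generated group having an abelian normal subgroup with virtually abelian
quotient. If $H\le\Lambda$ has infinite index, then the images of $H$ in finite quotients of $\Lambda$ have unbounded index.
\end{lemma}

\underline{Proof.} Otherwise the profinite closure $\Lambda_1$ of $H$ has finite index in $\Lambda$, and no proper subgroup
of finite index in $\Lambda_1$ contains $H$. But $H\ne\Lambda_1$, so $H$ lies in a maximal subgroup of the finitely generated
group $\Lambda_1$. In a finitely generated abelian-by-(polycyclic-by-finite) group all maximal subgroups have finite index
(\cite{Hall-sol}, \cite{Ros}), a contradiction. $\square$

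\vspace{.15cm}
The first Grigorchuk group $\GG$ is generated by four involutions $a,b,c,d$ acting on binary words. The generator $a$ changes the
first letter, and
$$b(0y)=c(0y)=0a(y),\quad d(0y)=0y,$$
$$b(1y)=1c(y),\quad c(1y)=1d(y),\quad d(1y)=1b(y)~.$$
It has subexponential growth \cite{Grig} and is transitive on each $Y_n=\{0,1\}^n$. The generators $b,c,d$ can change only the
letter that follows the first $0$. Hence, up to loops and multiple edges, the Schreier graph on $Y_n$ is a path with ends
$1^n$ and $1^{n-1}0$. The map $\iota$ that changes the last letter commutes with $\GG$ on $Y_n$.

\begin{lemma}\label{inverted} There are $\alpha<1$ and $C\ge1$ with the following property. Let $n\ge 3$, $r\ge 1$, and let $y\in Y_n$ begin with
$1^{n-2}$. For any word of length at most $r$ in $a,b,c,d$, the images of $y$ under its prefixes form a set of at most
$Cr^\alpha$ points.
\end{lemma}

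\underline{Proof.} For the infinite word $1^\infty$ in place of $y$ this is \cite[Prop. 4.4]{BE}, written for a left action. The
same bound follows for $1^{n-2}\in Y_{n-2}$, and the equivariant map $Y_n\to Y_{n-2}$ has fibres of size $4$. $\square$

\vspace{.15cm}
We now introduce the target groups. Let $\Theta$ be a graph with vertex set $E$ and $D\le{\rm Aut}(\Theta)$. Let $X$ be a
non-empty finite set with a given permutation group $B_X\le\Sym(X)$. Define the graph $\Theta_X$ on $E\times X$ by joining
$(e,x)$ to $(e',x')$ whenever $e$ is adjacent to $e'$, and put
$$P(\Theta,D,X)=W(\Theta_X)\rtimes(D\times B_X)~.$$
The generators of $W(\Theta_X)$ are denoted $[e,x]$ and called {\it lamps}. If $W(\Theta)\rtimes D\in\PP$, then
$P(\Theta,D,X)\in\PP$.

The main special case is as follows. Let $K$ be a finite set with $|K|\ge6$ and let $k\in\N$. The vertices of $\Theta$ are the pairs
$(e,j)$, where $e$ is a two-element subset of $K$ and $1\le j\le k$. Distinct vertices $(e,j)$, $(e',j')$ are adjacent if
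$e\cap e'\neq\emptyset$. Put $U(K,k,X)=P(\Theta,\Sym(K),X)\in\PP$. We say that the lamp $[e,j,x]$ {\it lies on} $e$ and has
{\it type} $j$ and {\it colour} $x$. Two lamps commute if they lie on disjoint pairs, or if they lie on the same pair and have the same type.
When $k=1$ we omit the type. Let $U^\circ$ be the subgroup of $U=U(K,k,X)$ generated by $\Alt(K)$ and all products $[e,j,x][e',j,x]$.

\begin{lemma}\label{Ucirc} The index $|U:U^\circ|$ is finite, and it is at most $4$ if $k=|X|=1$. The normal closure of $\Alt(K)$ in
$U^\circ$ is $U^\circ$. The group $U^\circ$ has no proper subgroups of index less than $|K|$.
\end{lemma}

\underline{Proof.} Let $W^\circ$ be generated by the products $[e,j,x][e',j,x]$. Modulo $W^\circ$ any lamp can be moved to a
pair disjoint from $e\cup e'$, where it commutes with such a product. Hence $W^\circ$ is normal in $W(\Theta_X)$. The quotient
is generated by $k|X|$ commuting involutions, and the first claim follows.

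Given $e,e'$, take a pair $f$ disjoint from both and $\xi\in\Alt(K)$ with $\xi(f)=f$, $\xi(e)=e'$. For $z=[e,j,x][f,j,x]$ we get
$\xi z\xi^{-1}z^{-1}=[e',j,x][e,j,x]$. This proves the second claim. The third follows from it, since $\Alt(K)$ acts trivially on any set with fewer
than $|K|$ points. $\square$

\section{Main Construction}
Fix $P=W\rtimes A\in\PP$, where $W=W(\Delta)$, and an epimorphism $g\mapsto\bar g$ of $P$ onto a finite group $B$. Put
\begin{equation}\label{X}
X=\bigsqcup_{v\in V}B/\bar C_v~,\qquad X^0=\{\bar\theta\,\bar C_v~|~\theta\in A,~v\in V\}\subseteq X~.
\end{equation}
Let $B_X$ be the image of $B$ in $\Sym(X)$. The image of $g\in P$ in $B_X$ is also denoted by $\bar g$.

\begin{prop}\label{constr} For any $k\in\N$ and any finite $Z\subset P\setminus W$ there are an arbitrarily large finite set $K$ and a
homomorphism $\phi:P\to U=U(K,k,X)$ with the following properties.

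$(a)$ The $B_X$-component of $\phi(g)$ is $\bar g$. The subgroup $\phi(A)$ lies in the finite part of $U$, and $A$ acts freely on $K$.
For $v\in V$, $\phi(v)$ is a product of lamps with colours in $X^0$ followed by an element of the finite part.

$(b)$ $\phi(W_T)$ is finite for every proper subset $T\subset V$.

$(c)$ Every finite subgroup of $P$ is mapped into a conjugate of the finite part.

$(d)$ $\phi(P)\supseteq U^\circ$.

$(e)$ For each $g\in Z$ there is $\xi\in\Alt(K)$ such that $\phi(g)\xi\phi(g)^{-1}\xi^{-1}$ is a non-trivial element of $\Alt(K)$.

\noindent If the projection $P\to A$ factors through $B$, then $\phi$ is admissible.
\end{prop}

The last claim follows from $(a)$ and $(d)$. Indeed, the kernel of $B\to B_X$ lies in $\bar C_v$, so it dies in $A$.
The rest of this section is the proof of $(a)$--$(e)$.

Call a finite graph without loops, with edges labelled by elements of $V$, a {\it scheme} if any two edges with a common vertex
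have labels adjacent in $\Delta$. In a scheme let $\pi(v)$ be the permutation of the vertices that exchanges the ends of each
$v$-edge. Distinct commuting generators give permutations with disjoint supports. Hence $\pi$ is an action of $W$.

Choose a walk $v_0,v_1,\dots,v_m$ in $\Delta$ such that $v_{i-1}\ne v_{i+1}$ for $0<i<m$ and
$\{v_1,\dots,v_{m-1}\}=V$. It exists because $\Delta$ is connected and a backtrack $u,v,u$ can be replaced by $u,v,u',u'',v,u$, where
$u',u''\ne u$ lie in a complete subgraph containing $v$.

We first build a scheme $K_0$ which is a tree. Take a triangle in $\Delta$ and a long path labelled alternately by two of its vertices.
At distinct inner vertices of this path hang further paths, called {\it legs}, whose labels read walks in $\Delta$ starting
at the third vertex of the triangle. As $\Delta$ is connected, the final part of each leg can be prescribed. We use the following legs.

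{\bf I.} For each $v\in V$ and each $j\le k$, four legs with the same final part. This part contains every label and ends with a
neighbour of $v$. The leaves of these legs will be called $p,p',q,q'$.

{\bf II.} Fix $u\in V$. For each $\vartheta\in A\setminus\{1\}$, two legs, with leaves $p_\vartheta$ and $q_\vartheta$, whose last
labels are adjacent to $u$ and to $\vartheta^{-1}(u)$ respectively.

{\bf III.} One leg whose last label is a neighbour of $v_0$ other than $v_1$. We prolong it by a path called the {\it core}. The
core is a union of {\it segments} $I_1,\dots,I_m$. The segment $I_i$ has $\ell_i$ vertices, its edges are labelled
$v_{i-1},v_i,\dots,v_{i-1},v_i$, and for $i<m$ its last edge is the first edge of $I_{i+1}$. Here $\ell_1,\dots,\ell_m$ are distinct odd
primes, to be chosen below.

Now let $K=A\times K_0$, where an edge of $K_0$ labelled by $v$ receives the label $\theta(v)$ in the copy $\{\theta\}\times K_0$. For every
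$\theta\in A$ add the following edges. For each pair of legs from II, join $(\theta,p_\vartheta)$ to $(\theta\vartheta,q_\vartheta)$ by
an edge labelled $\theta(u)$. For each quadruple of legs from I, join $(\theta,p)$ to $(\theta,q)$ and $(\theta,p')$ to $(\theta,q')$ by
edges labelled $\theta(v)$. These last two edges are called {\it marked}, and together they form a {\it port}. The port has label
$\theta(v)$, type $j$ and colour $\bar\theta\,\bar C_v$. Its {\it first side} is the pair $\{(\theta,p),(\theta,p')\}$ and its
{\it second side} is $\{(\theta,q),(\theta,q')\}$.

The graph $K$ is a scheme, and it stays connected when the marked edges are deleted. We use the letter $K$ for its vertex set too.
The group $A$ acts freely on $K$ by left multiplication on the first coordinate, and $\theta$ takes $v$-edges to $\theta(v)$-edges. So $\pi$
extends to an action of $P$ on $K$. Write $I^\theta$ for the vertex set of the core in the copy $\{\theta\}\times K_0$, and $I_i^\theta$ for its segments.

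Let $\beta$ be $2|A|$ plus the number of vertices of $K$ outside the cores. This number does not depend on the primes $\ell_i$. Choose each $\ell_i$
greater than $\beta$, $|B|$ and $2r+10$, where $r$ bounds the length of $w$ for all $g=w\theta\in Z$ ($w\in W$, $\theta\in A$).
By enlarging the primes we can make $K$ as large as we wish.

To each port attach two lamps of its type and colour, one on each side. Let $\lambda_v$ be the product of the lamps attached to all ports
labelled $v$. They lie on disjoint pairs, so they commute. Writing $\hat g=(\pi(g),\bar g)\in\Sym(K)\times B_X$, we define
$$\phi(v)=\lambda_v\hat v~~(v\in V),\qquad \phi(\theta)=\hat\theta~~(\theta\in A)~.$$

\begin{lemma} These formulas define a homomorphism satisfying $(a)$, $(b)$, $(c)$ and $(e)$.
\end{lemma}

\underline{Proof.} The colour of a port labelled $v$ is fixed by $\bar C_v$, because $\theta C_{v'}\theta^{-1}=C_{\theta(v')}$. So $\hat v$
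exchanges the two lamps of every such port, and $\phi(v)^2=1$. If $v'\ne v$ commutes with $v$, then no $v'$-edge meets a $v$-edge and $v'\in C_v$. Hence
$\hat v'$ and $\lambda_{v'}$ commute with each lamp of $\lambda_v$, and vice versa. Thus $\phi(v)$ and $\phi(v')$ commute. Finally,
$\hat\theta\lambda_v\hat\theta^{-1}=\lambda_{\theta(v)}$. So $\phi$ is a homomorphism, and $(a)$ is clear.

$(b)$ For $w\in W_T$ we have $\phi(w)=\lambda\hat w$, where $\lambda$ is a product of lamps obtained from the lamps of ports by conjugating with
elements $\hat w'$, $w'\in W_T$. The final part of each leg from I contains an edge whose label is not in $T$, and $W_T$ cannot move a
vertex across that edge. The four legs of a port have equally labelled final parts. Therefore $W_T$ moves the two points of a side in parallel,
within these final parts. So two of the lamps in question either lie on disjoint pairs, or lie on the same pair and have the same type.
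Thus they all commute, and $\phi(W_T)$ is finite. Note also that none of these lamps meets a core.

$(c)$ By Lemma \ref{cox} it suffices to consider $W_T\rtimes A_T$, where the elements of $T$ commute. The sides of the ports with labels in $T$ are
pairwise disjoint. Let $\mu$ be the product of the lamps on their first sides. Then $\phi(A_T)$ commutes with $\mu$, and
$\mu\hat v\mu\hat v=\lambda_v$ for $v\in T$. Hence $\phi(g)=\mu\hat g\mu^{-1}$ for all $g\in W_T\rtimes A_T$.

$(e)$ Let $g=w\theta\in Z$, so that $\theta\neq1$. Then $\phi(g)=\lambda\hat g$, where the lamps of $\lambda$ lie within distance $r$ of the marked edges. Let $\xi$ be a
$3$-cycle on points of $I^1$ at distance more than $2r$ from the complement of $I^1$. The $3$-cycle $\xi'=\pi(g)\xi\pi(g)^{-1}$ is supported in
$I^\theta$, at distance more than $r$ from the complement of $I^\theta$. So it commutes with $\lambda$, and $\phi(g)\xi\phi(g)^{-1}\xi^{-1}=\xi'\xi^{-1}\ne1$. $\square$

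\begin{lemma} $\phi(P)$ contains $\Alt(K)$.
\end{lemma}

\underline{Proof.} Let $v,v'$ be adjacent in $\Delta$, and consider the components of the subgraph of $K$ formed by the edges with these two labels. A
component containing two consecutive edges of a core is a segment $I_i^\theta$. On it $\pi(vv')$ acts as an $\ell_i$-cycle. Every other
component has at most $\beta$ vertices. Therefore
$$\phi(vv')^{|B|\beta!}=\lambda\sigma~,$$
where $\sigma\in\Sym(K)$ is a product of $\ell_i$-cycles, one on each segment that is a component. By the proof of $(b)$, $\lambda$ is a product of commuting
lamps that do not meet the cores. Hence $\sigma^2\in\phi(P)$.

Since the primes are distinct, further powers give us elements $\sigma_{\theta,i}\in\phi(P)\cap\Sym(K)$, for all $\theta\in A$ and $i\le m$, of the following form.
The permutation $\sigma_{\theta,i}$ acts as an $\ell_i$-cycle on $I_i^{\theta'}$ whenever $\theta'\{v_{i-1},v_i\}=\theta\{v_{i-1},v_i\}$, and it fixes all
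other points.

These elements generate a subgroup $J\le\prod_\theta\Alt(I^\theta)$, which projects onto each factor by Lemma \ref{perm}$(a)$. Suppose that
$\theta\{v_{i-1},v_i\}=\theta'\{v_{i-1},v_i\}$ for all $i$. Intersecting consecutive pairs we get $\theta(v_i)=\theta'(v_i)$ for $0<i<m$, so
$\theta=\theta'$. Thus for $\theta\neq\theta'$ some $\sigma_{\theta,i}$ is trivial on $I^{\theta'}$ and non-trivial on $I^\theta$. By Lemma \ref{perm}$(b)$,
$\Alt(I^1)\le J$.

Let $K'\supseteq I^1$ be a maximal subset of $K$ with $\Alt(K')\le\phi(P)$. If $K'\ne K$, some unmarked edge joins a point $y\in K'$ to a point $y'\notin K'$.
Let $v$ be its label. Choose distinct inner vertices $y_1,y_2\ne y$ of the core $I^1$. The points $y'$, $\pi(v)y_1$, $\pi(v)y_2$ do not lie on
marked $v$-edges. So $\phi(v)$ conjugates the $3$-cycle $(y~y_1~y_2)$ to the $3$-cycle on these three points. The last two of them are in $I^1$, hence
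$\Alt(K'\cup\{y'\})\le\phi(P)$, a contradiction. $\square$

\begin{lemma} $\phi(P)$ contains $U^\circ$.
\end{lemma}

\underline{Proof.} Fix a type $j$. Call a colour $x$ {\it good} if $[e,j,x][e',j,x]\in\phi(P)$ for some pairs $e,e'$ with $|e\cap e'|=1$. Conjugating by
$\Alt(K)$ and multiplying, we then get this product for all $e,e'$. So we must show that every colour is good.

For $v\in V$ consider the port of type $j$, label $v$ and colour $x=\bar C_v$ in the copy $\{1\}\times K_0$. Let $\{p,p'\}$ and $\{q,q'\}$ be its sides. Choose distinct points $y_1,y_2$
that lie on no $v$-edge, for example inside a segment that does not involve $v$. Put $\xi=(p~y_1~y_2)$ and $\xi'=(q~y_1~y_2)$. Then $\phi(P)$ contains
$$\phi(v)\,\xi\,\phi(v)^{-1}\xi'^{-1}=\lambda_v\,\xi'\lambda_v^{-1}\xi'^{-1}=[\{q,q'\},j,x]\,[\{y_1,q'\},j,x]~.$$
So $\bar C_v$ is good.

Now let $x$ be good and $z\in V\cup A$. Take $e,e'$ consisting of inner vertices of a core, with $|e\cap e'|=1$. Their images under $\pi(z)$ meet no marked edge.
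Hence $\phi(z)$ conjugates $[e,j,x][e',j,x]$ to $[\pi(z)e,j,\bar zx][\pi(z)e',j,\bar zx]$, and $\bar zx$ is good. By (\ref{X}) all colours are good. $\square$

\vspace{.15cm}
This completes the proof of Proposition \ref{constr}. When we apply it with $B=A$ and the natural projection, we identify $B_X$ with $A$.

\section{Lowering the Growth Rate}

\begin{lemma}\label{growth} For any $P\in\PP$, finite $S\subset P$ and $\varepsilon>0$ there is an admissible homomorphism $\phi':P\to P'$ with
$\omega\bigl(\phi'(S)\bigr)<1+\varepsilon$.
\end{lemma}

\underline{Proof.} Let $\phi:P\to U=U(K,6,X)$ be given by Proposition \ref{constr} with $B=A$. For $n\ge3$ put $\Omega=K\times Y_n$ and
$U_n=U(\Omega,1,X)$. The subsets $\{i\}\times Y_n$ will be called {\it blocks}. Put
$$y_0=1^n,\qquad y_*=1^{n-2}00,\qquad t_i=\{(i,y_0),(i,\iota y_0)\}\subset\Omega~.$$
Define $\psi_n:U\to U_n$ as follows. It is the identity on $A$, and $\Sym(K)$ permutes the blocks. For $e=\{i,i'\}$:

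-- the lamps $[e,j,x]$ with $j=1,2,3,4$ go to the permutations acting as $a,b,c,d$, respectively, on the blocks $i$ and $i'$, and trivially elsewhere;

-- the lamp $[e,5,x]$ goes to the transposition of $(i,y_*)$ and $(i',y_*)$;

-- the lamp $[e,6,x]$ goes to $[t_i,x][t_{i'},x]$.

\noindent These images are involutions, and the assignment is equivariant under $\Sym(K)\times A$. Images of lamps on disjoint pairs involve disjoint sets of blocks, so they
commute. Images of lamps on the same pair and of the same type commute as well. Hence $\psi_n$ is a homomorphism.

The lamps of types $1$--$4$ allow us to move points in two given blocks independently, at the cost of acting on a third block. So $\psi_n(U)$ contains all
transpositions of points from different blocks, and hence all of $\Sym(\Omega)$. Therefore it contains $[f,x][f',x]$ for all disjoint pairs $f,f'\subset\Omega$, and thus
for all pairs. By Lemma \ref{Ucirc}, $\psi_n(U)$ has finite index in $U_n$. So $\psi_n\phi$ is admissible.

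Let $\Sigma$ be the finite generating set of $U$ consisting of all lamps and the finite part. We claim that there is a function $F$ with
$\log F(r)=o(r)$ such that
\begin{equation}\label{F}
\gamma_{\psi_n(\Sigma)}(r)\le F(r)\quad\mbox{whenever }2^{n-1}>2r+1~.
\end{equation}

Take a word of length $r$ in $\Sigma$. Delete the lamps of types $5$ and $6$ from its prefix of length $l$, and let $g_l$ be the image of the remaining word. We may regard
$g_l$ as an element of $(\GG\wr\Sym(K))\times A$. For each $i\in K$, the $i$-th coordinates of $g_0,\dots,g_r$ in $\GG^K$ are represented by prefixes of one word of length
at most $r$ in $a,b,c,d$. So there are at most
$$|A|\,|K|!\,\gamma_{\{a,b,c,d\}}(r)^{|K|}$$
possibilities for $g_r$. By Lemma \ref{inverted}, each of the sets
$$O_*=\{g_l(i,y_*)~|~i\in K,~l\le r\},\qquad O_0=\{g_l(i,y_0)~|~i\in K,~l\le r\}$$
has at most $N=\lceil C|K|r^\alpha\rceil$ points. Each lies in a set of at most $N'=|K|(2r+1)$ points that does not depend on the word, because $Y_n$ is a path.

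In $Y_{n-1}$ the points $y_0$ and $\iota y_0$ project to one end of the path, and $y_*$ projects to the other end. So in $Y_n$ the point $y_*$ is at distance more than $2r$ from
$y_0$ and $\iota y_0$. Letting $\iota$ act on the second coordinate of $\Omega$, we conclude that $O_*$ is disjoint from $O_0\cup\iota O_0$.

It follows by induction on $l$ that the image of the prefix of length $l$ has the form $\lambda_l\sigma_lg_l$. Here $\sigma_l$ is a permutation supported in $O_*$, and $\lambda_l$ is a
product of lamps lying on pairs $\{z,\iota z\}$ with $z\in O_0$. Indeed, a letter of type $5$ contributes a transposition of two points of $O_*$. A letter of type $6$ contributes
two lamps on pairs $\sigma_lg_l(t_i)$, and $\sigma_lg_l(t_i)=g_l(t_i)$ has the stated form.

Two pairs $\{z,\iota z\}$ are equal or disjoint, so all these lamps commute. Thus there are at most $(N'|X|+1)^{N|X|}$ possibilities for $\lambda_r$. The permutation $\sigma_r$
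is a product of at most $N$ transpositions of a fixed set with at most $N'$ points, so there are at most $(N')^{2N}$ possibilities for it. Since $\alpha<1$ and $\GG$ has subexponential
growth, the product of the three bounds is a function $F$ as in (\ref{F}).

Suppose that the elements of $\phi(S)$ have length at most $L$ with respect to $\Sigma$. Choose $r$ with $F(r)^{L/r}<1+\varepsilon$, and then $n$ as in (\ref{F}). We obtain
$$\omega\bigl(\psi_n\phi(S)\bigr)\le\omega\bigl(\psi_n(\Sigma)\bigr)^L\le F(r)^{L/r}<1+\varepsilon~.\quad\square$$

\section{The Alternative for Subgroups}

\begin{lemma}\label{alt} For any $P\in\PP$ and any finitely generated $H\le P$ there is an admissible homomorphism $P\to P'$ under which the image of $H$ is finite or has finite
index in $P'$.
\end{lemma}

\underline{Proof.} Let $\phi:P\to U=U(K,3,X)$ be given by Proposition \ref{constr} with $B=A$. We first construct a sequence of homomorphisms from $U$ that converges to a homomorphism
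into a virtually metabelian group.

Let $n$ be a positive multiple of $4$, or $n=\infty$. Write $\Z_n=\Z/n\Z$ and $\Z_\infty=\Z$. Let $D_n\le\Sym(\Z_n)$ be generated by the reflections $\rho_1(y)=-y$ and $\rho_2(y)=1-y$.
The group $D_n\wr\Sym(K)$ acts on $K\times\Z_n$. Let $E_n$ be the set of pairs $\{(i,y),(i',y')\}$ with $i\ne i'$. Define a graph $\Theta_n$ on $E_n$ by joining two pairs if one contains a
point $(i,y)$, the other contains a point $(i,z)$, and the distance from $y$ to $z$ in the cycle $\Z_n$ is at least $n/4$. The graph $\Theta_\infty$ has no edges. Put
$$Q_n=P\bigl(\Theta_n,\,D_n\wr\Sym(K),\,X\bigr)~.$$

Suppose $n<\infty$. A pair containing $(i,y)$ and a pair containing $(i',y')$, where $i'\ne i$, are both adjacent to $\{(i,y+n/2),(i',y'+n/2)\}$. So $\Theta_n$ is connected. Shifting one point of a pair by multiples of $n/4$
gives a complete subgraph on four vertices. Hence $Q_n\in\PP$.

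For every $n\le\infty$ define $\psi_n:U\to Q_n$ to be the identity on $\Sym(K)\times A$. For $e=\{i,i'\}$ and $j=1,2$, send $[e,j,x]$ to the element acting as $\rho_j$ in the coordinates $i$ and $i'$.
Send $[e,3,x]$ to the lamp $[\{(i,0),(i',0)\},x]$. The relations of $U$ are checked as in Lemma \ref{growth}. The images of the lamps of types $1$ and $2$, together with $\Sym(K)$, act transitively on $E_n$.
So $\psi_n(U)$ contains all lamps of $Q_n$, and $\psi_n\phi$ is admissible for $n<\infty$.

A word of length $r$ in the generators of $U$ involves only lamps whose points have second coordinates in $[-r,r]$. These lamps commute in $Q_n$ when $n>8r$. Consequently
\begin{equation}\label{limit}
\psi_\infty(z)=1\quad\Longrightarrow\quad\psi_n(z)=1\mbox{ for all sufficiently large }n~.
\end{equation}
Put $\chi=\psi_\infty\phi$ and $\Lambda=\chi(P)$. In $Q_\infty$ the lamps generate an abelian normal subgroup with virtually abelian quotient, so Lemma \ref{metab} applies to $\Lambda$. By
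Proposition \ref{constr}$(b)$ there is $\kappa$ with $|\chi(C_v)|\le\kappa$ for all $v\in V$.

\vspace{.15cm}
\noindent{\it Case 1.} The subgroup $\chi(H)$ has finite index in $\Lambda$. Then $P_0=\chi^{-1}(\chi(H))$ has finite index in $P$, so it is generated by finitely many elements $g_i$. Choose $h_i\in H$ with
$\chi(g_i)=\chi(h_i)$. By (\ref{limit}), for large $n$ we have $\psi_n\phi(g_i)=\psi_n\phi(h_i)$ for all $i$. Hence $\psi_n\phi(H)=\psi_n\phi(P_0)$, and this subgroup has finite index in $Q_n$.

\vspace{.15cm}
\noindent{\it Case 2.} The subgroup $\chi(H)$ has infinite index in $\Lambda$. Write the generators of $H$ as words in $V\cup A$, of total length at most $L\ge1$, and put $s=L|A||V|$. By Lemma \ref{metab}, $\Lambda$ has a finite
quotient in which the image of $H$ has index greater than $8\kappa^2s^2$. Let $B$ be the image of $P$ in the direct product of this quotient with $A$. Then
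\begin{equation}\label{index}
|B:\bar H|>8\kappa^2s^2\quad\mbox{and}\quad|\bar C_v|\le\kappa~\mbox{ for all }v\in V~.
\end{equation}
Apply Proposition \ref{constr} again, with this $B$ and with $k=1$. We get an admissible homomorphism $\phi_1:P\to U_1=U(K_1,1,X_1)$. By $(a)$, there is a set $X_2\subseteq X_1$ with $|X_2|\le s$ such that the image of each
generator of $H$ is a product of lamps with colours in $X_2$ followed by an element of the finite part. Hence the image of every element of $H$ is a product of lamps with colours in $\bar HX_2$ followed by an element of the finite part.

Call two colours {\it close} if they coincide or both lie in $b\bar HX_2$ for some $b\in B$. Call them {\it far} otherwise. These relations are symmetric and $B$-invariant. If $x\in b\bar HX_2$, we can change $b$ within the coset
$b\bar H$ so that $x\in bX_2$. For a given $x$ there are at most $\kappa s$ such elements $b$, because point stabilizers in $B$ have order at most $\kappa$. So, by (\ref{index}), the number of colours close to $x$ is at most
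$$1+\kappa s^2|\bar H|\le2\kappa s^2|\bar H|<\frac{|B|}{4\kappa}\le\frac{|X_1|}{4}~.$$

Let $P'$ be the quotient of $U_1$ in which any two lamps with close colours commute. It has the same finite part as $U_1$. In its graph, $[e,x]$ is adjacent to $[e',x']$ exactly when $|e\cap e'|=1$ and $x,x'$ are far.
For any three colours there is a colour far from all of them. It follows that any two vertices of the graph have a common neighbour, and that each vertex lies in a complete subgraph on four vertices. Thus $P'\in\PP$, and
the composition $P\to U_1\to P'$ is admissible. The lamps with colours in $\bar HX_2$ generate a finite abelian subgroup of $P'$. Therefore the image of $H$ in $P'$ is finite. $\square$

\section{Proof of Theorem \ref{main}}
A composition of admissible homomorphisms is admissible, and each of the properties 1)--4) survives composition with a further admissible homomorphism. So we may achieve them one after another, each time replacing
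$P,S,Z,H,G$ by the new group and the images in it. We may assume that $1\in Z$.

By Lemma \ref{cox}$(a)$ there is a finite quotient $B$ of $P$ in which every element $g^{-1}g'$, where $g\neq g'$ are in $Z$, lies outside some $\bar C_v$. We can assume that $P\to A$ factors through $B$. The map $P\to B_X$ is
then injective on $Z$. So Proposition \ref{constr} gives an admissible homomorphism with property 1).

After this step the non-trivial elements of $Z$ lie outside $W$. Apply Proposition \ref{constr} to the set $Z\setminus\{1\}$, with $B=A$ and $|K|>|P:G|$. By $(d)$, the index of $\phi(G)\cap U^\circ$ in $U^\circ$ is less than $|K|$.
So $\phi(G)\supseteq U^\circ$ by Lemma \ref{Ucirc}. For non-trivial $g\in Z\cap G$, property $(e)$ shows that the normal closure of $\phi(g)$ in $\phi(G)$ meets the simple group $\Alt(K)$ non-trivially. Hence it contains $\Alt(K)$, and
by Lemma \ref{Ucirc} it contains $U^\circ$. This gives 2).

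Properties 3) and 4) are provided by Lemmas \ref{alt} and \ref{growth}. $\square$

\section{Constructing Just Infinite Quotients}
Suppose we are given a sequence of groups from $\PP$ and homomorphisms
\begin{equation}\label{seq}
P_1\to P_2\to P_3\to\dots
\end{equation}
each with image of finite index. Let $\Phi_i:P_1\to P_i$ be the compositions. Their images also have finite index. Fix a finite generating set $S$ of $P_1$ and put
$$\Gamma=P_1\Big/\bigcup_i\ker\Phi_i~.$$

\begin{lemma}\label{lim} Assume that $\inf_i\omega\bigl(\Phi_i(S)\bigr)=1$. Assume also that for each finitely generated $H\le P_1$ some $\Phi_i(H)$ is finite or has finite index in $P_i$. Then $\Gamma$ is an infinite periodic group of
intermediate growth, and each of its finitely generated subgroups is finite or has finite index.
\end{lemma}

\underline{Proof.} The group $\Gamma$ is a quotient of every $\Phi_i(P_1)$. So it has subexponential growth, and the claim about subgroups holds. If $\Gamma$ were finitely presented, it would be isomorphic to some $\Phi_i(P_1)$,
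which contains a non-abelian free subgroup. This is impossible, so $\Gamma$ is not virtually nilpotent. In particular, it is infinite, and its growth is not polynomial by Gromov's theorem \cite{Gromov}. No cyclic subgroup has finite index in
$\Gamma$, so all of them are finite. $\square$

\vspace{.15cm}
\underline{Proof of Theorem \ref{hji}.} Take any $P_1\in\PP$. Let $H_1,H_2,\dots$ be all its finitely generated subgroups. Let $G_1,G_2,\dots$ be a list of its subgroups of finite index in which each of them occurs infinitely often. Let
$Z_1\subset Z_2\subset\dots$ be finite sets containing $1$ and exhausting $P_1$. Given $P_i$ and $\Phi_i$, obtain $P_i\to P_{i+1}$ by applying Theorem \ref{main} to the $\Phi_i$-images of $S,Z_i,H_i,G_i$, with $\varepsilon=1/i$.
Lemma \ref{lim} applies to the resulting group $R=\Gamma$.

Let $g\in P_1$ have non-trivial image in $R$, and let $g\in Z_i$. By 1), $g$ has non-trivial image in the finite part $A_{i+1}$ of $P_{i+1}$. All the homomorphisms are admissible, so $P_1\to A_{i+1}$ factors through every $\Phi_j$ with $j>i$, and
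hence through $R$. Thus $R$ is residually finite.

Now let $R_0\le R$ have finite index, let $G\le P_1$ be its preimage, and let $g\in G$ have non-trivial image in $R$. Choose $i$ with $G_i=G$ and $g\in Z_i$. By 2), the normal closure of $\Phi_{i+1}(g)$ in $\Phi_{i+1}(G)$ has finite index.
So the normal closure of the image of $g$ in $R_0$ has finite index as well. Hence $R$ is hereditarily just infinite. $\square$

\section{Constructing Simple Quotients}
Here we also need homomorphisms that are not admissible, in order to destroy the finite quotients.

\begin{lemma}\label{conj} Let $P\in\PP$, let $G\le P$ have finite index, and let $n\in\N$. There is a homomorphism $\phi:P\to P'\in\PP$ such that

$\bf 1)$ $|P':\phi(G)|\le4$, and $P'$ contains the symmetric group of degree $n$;

$\bf 2)$ $\phi$ is injective on every finite subgroup of $P$;

$\bf 3)$ for any two embeddings $f_1,f_2$ of a finite group $F$ into $P$, the embeddings $\phi f_1$ and $\phi f_2$ are conjugate in $P'$.
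\end{lemma}

\underline{Proof.} By Lemma \ref{cox} there is a finite quotient $B$ for which $P\to B_X$ is injective on representatives of all conjugacy classes of finite subgroups. Let $\phi_1:P\to U_1$ be given by Proposition \ref{constr} for this $B$.
It is injective on finite subgroups. By $(c)$, it maps each of them into a conjugate of the finite part $A_1$ of $U_1$.

Apply Proposition \ref{constr} to $U_1$, with the trivial group as $B$, with $k=1$, and with $|K|$ greater than $n$ and $|U_1:\phi_1(G)|$. Then identify all colours, that is, pass to the quotient $P'=U(K,1,\{x\})$ of $U(K,1,X)$.
Let $\phi:P\to P'$ be the composition of the three maps. Property 1) follows from $(d)$ and Lemma \ref{Ucirc}. By $(a)$, the group $A_1$ is mapped into $\Sym(K)$ and acts freely on $K$. This gives 2). It also shows that $\phi f_1$ and $\phi f_2$ are
conjugate to homomorphisms $F\to\Sym(K)$ defining free actions. Any two free actions of $F$ on $K$ are isomorphic, and 3) follows. $\square$

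\vspace{.15cm}
\underline{Proof of Theorem \ref{simple}.} Take any $P_1\in\PP$ and list its finitely generated subgroups $H_1,H_2,\dots$. Given $P_i$ and $\Phi_i$, define $P_i\to P_{i+1}$ as a composition of two maps. The first is given by Theorem \ref{main} for
$\Phi_i(S)$, $\Phi_i(H_i)$ and $\varepsilon=1/i$, with $Z$ containing representatives of all conjugacy classes of finite subgroups of $P_i$. The second is given by Lemma \ref{conj}, where $G$ is the image of $P_1$ and $n=i$.

Let $M$ be the inductive limit of the resulting sequence (\ref{seq}). The image of $P_1$ in $M$ is the group $\Gamma$, and it satisfies the conclusion of Lemma \ref{lim}. Since $|P_i:\Phi_i(P_1)|\le4$ for all $i$, we have $|M:\Gamma|\le4$.
Hence $M$ is an infinite periodic group.

All maps in the sequence are injective on finite subgroups. So $M$ contains all finite symmetric groups, and thus all finite groups. Two embeddings of a finite group into $M$ lift to embeddings into some $P_i$, and these become conjugate in $P_{i+1}$.
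This proves 2). In particular, elements of $M$ of equal order are conjugate.

Let $g,h\in M$ have orders $m\ge2$ and $n\ge1$. There is a finite group containing two elements of order $m$ whose product has order $n$ (this is obvious for $n=1$; for $n\ge2$ see \cite{Miller}). Embedding it into $M$, we see that $h$ is a product of two conjugates of $g$. So $M$ is simple.

An infinite simple group has no proper subgroups of finite index. Therefore $M=\Gamma$ is finitely generated and of intermediate growth, and by Lemma \ref{lim} each of its proper finitely generated subgroups is finite. This proves 1). $\square$

\vspace{.15cm}
\underline{Proof of Corollary \ref{divisible}.} The first two claims were established in the previous proof. Let $g\in M$ have order $n$. A free group has a finite quotient in which the given non-trivial element $w$ has order exactly $n$ \cite{Stebe}.
Embed this quotient into $M$. Then $w$ takes a value of order $n$ in $M$, and this value is conjugate to $g$. $\square$

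\begin{thebibliography}{99}

\bibitem{BE} L. Bartholdi, A. Erschler, {\it Growth of permutational extensions}, Invent. Math. 189 (2012), 431--455.

\bibitem{Buran} M. Buran, {\it Alternating quotients of right-angled Coxeter groups}, arXiv:1906.00857.

\bibitem{Davis} M. Davis, {\it The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, {\it Groups of positive weighted deficiency and their applications}, J. Reine Angew. Math. 677 (2013), 71--134.

\bibitem{Grig} R. Grigorchuk, {\it Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem{Grig-Milnor} R. Grigorchuk, {\it Milnor's problem on the growth of groups and its consequences}, in: Frontiers in Complex Dynamics, Princeton Univ. Press, 2014, 705--773.

\bibitem{Grig-gap} R. Grigorchuk, {\it On the Gap Conjecture concerning group growth}, Bull. Math. Sci. 4 (2014), 113--128.

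\bibitem{Gromov} M. Gromov, {\it Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--73.

\bibitem{Guba} V. Guba, {\it A finitely generated complete group}, Izv. Akad. Nauk SSSR Ser. Mat. 50 (1986), 883--924.

\bibitem{Hall-Euler} P. Hall, {\it The Eulerian functions of a group}, Quart. J. Math. 7 (1936), 134--151.

\bibitem{Hall-univ} P. Hall, {\it Some constructions for locally finite groups}, J. London Math. Soc. 34 (1959), 305--319.

\bibitem{Hall-sol} P. Hall, {\it On the finiteness of certain soluble groups}, Proc. London Math. Soc. 9 (1959), 595--622.

\bibitem{MO} K. Mikhajlovskii, A. Ol'shanskii, {\it Some constructions relating to hyperbolic groups}, London Math. Soc. Lecture Note Ser. 252 (1998), 263--290.

\bibitem{Miller} G. A. Miller, {\it On the product of two substitutions}, Amer. J. Math. 22 (1900), 185--190.

\bibitem{Min} A. Minasyan, {\it On residualizing homomorphisms preserving quasiconvexity}, Comm. Algebra 33 (2005), 2423--2463.

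\bibitem{Mur} A. Muranov, {\it Diagrams with selection and method for constructing boundedly generated and boundedly simple groups}, Comm. Algebra 33 (2005), 1217--1258.

\bibitem{Nek} V. Nekrashevych, {\it Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. 187 (2018), 667--719.

\bibitem{Olsh80} A. Ol'shanskii, {\it On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk 35 (1980), no. 4, 199--200.

\bibitem{Olsh93} A. Ol'shanskii, {\it On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993), 365--409.

\bibitem{OOS} A. Ol'shanskii, D. Osin, M. Sapir, {\it Lacunary hyperbolic groups}, Geom. Topol. 13 (2009), 2051--2140.

\bibitem{Ros} J. Roseblade, {\it Group rings of polycyclic groups}, J. Pure Appl. Algebra 3 (1973), 307--328.

\bibitem{SS} R. Sauer, E. Schesler, {\it Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

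\bibitem{Stebe} P. Stebe, {\it Conjugacy separability of certain free products with amalgamation}, Trans. Amer. Math. Soc. 156 (1971), 119--129.

\bibitem{Wie} H. Wielandt, {\it Finite Permutation Groups}, Academic Press, 1964.

\bibitem{Wilton} H. Wilton, {\it Alternating quotients of free groups}, Enseign. Math. 58 (2012), 49--60.

\end{thebibliography}

\end{document}
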